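\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\title{Moishezon threefolds with the homology of projective space}
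\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
A compact K\"ahler threefold homotopy equivalent to $\CP^3$ is isomorphic to $\bP^3$, and so is a Moishezon threefold homeomorphic to $\CP^3$. We show that the common generalization of these theorems is false. Among the infinitely many smooth manifolds homotopy equivalent to $\CP^3$, exactly three admit a Moishezon complex structure. Their first Pontryagin classes are $4x^2$, $-20x^2$ and $28x^2$, where $x$ generates $H^2$.

More generally, we determine which closed simply connected manifolds with the integral homology of $\CP^3$ admit a complex structure in Fujiki's class $\mathcal{C}$. Four of them are K\"ahler. The full list contains two infinite series, and every manifold on it underlies a smooth proper rational algebraic space.
\end{abstract}

\section{Introduction}

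Let $M$ be a closed, simply connected, oriented smooth manifold with the integral homology groups of $\CP^3$. We call it a \emph{homology $\CP^3$}. For a generator $x\in H^2(M,\bZ)$, set
\[
d:=\int_M x^3,\qquad p:=\int_M p_1(M)\,x .
\]
Changing the generator or the orientation replaces $(d,p)$ by $(-d,-p)$. By Wall and Jupp \cite{Wal66,Jup73}, $M$ is determined up to diffeomorphism by $\pm(d,p)$ and by whether it is spin. By Novikov's theorem these data are homeomorphism invariants. The manifolds homotopy equivalent to $\CP^3$ are those with $d=\pm1$. They form an infinite sequence $M_k$, $k\in\bZ$, with $(d,p)=(1,4+24k)$ and $M_0=\CP^3$.

Which of these manifolds are algebraic? The question goes back to Hirzebruch and Kodaira \cite{HK57}, and for projective or K\"ahler structures its answer is classical. There are four: those underlying $\bP^3$, the quadric $Q^3$, and the Fano threefolds $V_5$ and $V_{22}$. In particular, a K\"ahler threefold with the homotopy type of $\CP^3$ is $\bP^3$ \cite{Fuj80,LW90}; see the survey \cite{Deb15}. The corresponding statement for $\CP^2$ holds with no K\"ahler hypothesis \cite{Yau77}. In dimension three some hypothesis is needed, because a complex structure on $S^6$ yields nonstandard ones on $\CP^3$; see \cite{LLZ26}.

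The natural next class consists of the Moishezon manifolds, that is, the smooth proper algebraic spaces over $\bC$ \cite{Art70}. Koll\'ar and Nakamura proved that a Moishezon threefold \emph{homeomorphic} to $\CP^3$ is $\bP^3$ \cite[5.3.5]{Kol91}, \cite{Nak87}. There are related results for quadrics and cubics \cite{Kol91,Nak96}. To our knowledge it has remained open whether the homotopy type suffices, as it does in the K\"ahler case. It does not.

\begin{exam}\label{ex:intro}
Let $S\cong\bP^1\times\bP^1$ be a hyperplane section of $Q^3$. For $m\geq2$, let $C\subset S$ be the image of the immersion
\[
\bP^1\to\bP^1\times\bP^1,\qquad t\mapsto\Big(t^2,\ t\,\frac{t^{m-1}+1}{t^{m-1}-1}\Big).
\]
Blow up $C$, taking its branches one at a time near each singular point. The transform of $S$ can then be contracted along the first projection. The result is a Moishezon homology $\CP^3$ with $(d,p)=(6-m,-4m)$. For $m=5$ it is diffeomorphic to $M_{-1}$, and for $m=7$ to $M_1$. See Section \ref{ss:ex2}.
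\end{exam}

Our main result answers the question for every homology $\CP^3$. Recall that a compact complex manifold is in Fujiki's class $\mathcal{C}$ if it is bimeromorphic to a compact K\"ahler manifold.

\begin{thm}\label{t:main}
For a homology $\CP^3$, the following are equivalent:
\begin{itemize}
\item[(1)] it admits a complex structure in class $\mathcal{C}$;
\item[(2)] it admits a Moishezon structure bimeromorphic to $\bP^3$;
\item[(3)] for a suitable generator $x$, its invariants appear in the following table.
\end{itemize}
\begin{center}
\begin{tabular}{c|l|l|l}
$r$ & $w_2$ & $d$ & $p$\\ \hline
$4$ & spin & $1$ & $4$\\
$3$ & not spin & $2$ & $2$\\
$2$ & spin & any integer $d\leq5$ & $4d-24$\\
$1$ & not spin & $22$, or any even integer $d\leq18$ & $d-48$
\end{tabular}
\end{center}
For every structure as in (1), the generator can be chosen so that moreover $c_1=rx$.
\end{thm}

Taking $d=\pm1$ leaves the pairs $(1,4)$, $(1,-20)$ and $(-1,-28)$. Hence:

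\begin{cor}\label{c:homotopy}
The homotopy projective space $M_k$ admits a Moishezon structure if and only if $k\in\{-1,0,1\}$.
\end{cor}

The four K\"ahler examples have the largest $d$ in their respective rows. Thus giving up projectivity extends the two lower rows indefinitely downward, but it neither raises the upper bounds nor fills the gap at $d=20$ in the classification of Fano threefolds. This is the harder half of the theorem. The difficulty is that the anticanonical bundle is big but need not be nef.

\begin{rem}
Our constructions combine two known ones. For a \emph{smooth} curve on a quadric surface, the blow-up and contraction in Example \ref{ex:intro} appear in \cite{Nak87} and \cite[\S5]{Kol91}; see \cite[Chapter 1]{Bon95} for an exposition. There the genus of the curve contributes to $b_3$. Blowing up a singular curve branch by branch is Hironaka's idea \cite[Appendix B]{Har77}, and it allows us to remove this contribution. For $r=1$ we generalize in the same way the inverses of the double projections of Fano threefolds of genus $9$ and $10$ \cite[\S4.3]{IP99}.

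For the upper bound when $r=1$, we first find an anticanonical surface with du Val singularities. This uses the minimal model program with a mobile boundary, as in Alexeev \cite{Ale94} and Mella \cite{Mel02}, and an indecomposability property like Mukai's \cite{Muk02}. We then deform the threefold together with the surface, following Beauville's treatment of Fano threefolds \cite{Bea04}.
\end{rem}

The paper is organized as follows. Section \ref{s:background} collects general facts and bounds the index $r$. Section \ref{s:bounds} bounds the degree, and so proves that (1) implies (3). Section \ref{s:examples} constructs the examples which show that (3) implies (2). That (2) implies (1) is clear.

\subsection{Conventions}\label{ss:conv}
We work over $\bC$ and write line bundles additively. In Sections \ref{s:background} and \ref{s:bounds}, $X$ is a compact complex threefold in class $\mathcal{C}$ whose underlying manifold is a homology $\CP^3$. A \emph{model} of $X$ is a birational morphism $\pi:W\to X$ with $W$ smooth and projective. We use freely Kawamata--Viehweg vanishing, the negativity lemma, and the minimal model program for projective threefolds \cite{KM98}. The negativity lemma is \'etale local on the target, so it applies to $\pi$. In particular, the classes of the $\pi$-exceptional prime divisors are linearly independent.

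\section{Moishezon threefolds of Picard number one}\label{s:background}

The Hodge decomposition and the $\partial\bar\partial$-lemma hold in class $\mathcal{C}$. So $h^{i,j}(X)=\delta_{ij}$ for $0\le i,j\le3$. A K\"ahler modification of $X$ also has $h^{2,0}=0$ and is therefore projective. Thus $X$ is Moishezon, and $\Pic X\cong H^2(X,\bZ)\cong\bZ$.

Let $L$ be the generator of $\Pic X$ which is big. Every nonzero effective divisor is linearly equivalent to a positive multiple of $L$. This applies in particular to the moving part of a linear system. Consequently, for all sufficiently divisible $m$, the system $|mL|$ has no fixed component and defines a generically finite map.

\begin{defn}
The \emph{index} $r$ and the \emph{degree} $d$ of $X$ are given by $K_X=-rL$ and $d=L^3$.
\end{defn}

Since $c_1c_2=24\chi(\cO_X)=24$, we have $r\neq0$ and $c_2\cdot L=24/r$. The manifold is spin if and only if $r$ is even. From $p_1=c_1^2-2c_2$ and Riemann--Roch we obtain
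\begin{equation}\label{e:rr}
p=r^2d-\frac{48}{r},\qquad \chi(tL)=\frac{d\,t(t+r)(2t+r)}{12}+\frac{2t}{r}+1 .
\end{equation}

The next two statements are essentially Koll\'ar's \cite[\S5.3]{Kol91}. We include the short proofs.

\begin{lem}\label{l:van}
For all $j\geq1$ we have $H^1(X,-jL)=0$.
\end{lem}

\begin{proof}
For sufficiently divisible $m$, choose a model on which $\pi^*(mjL)\sim A+F$, with $A$ free and big, and $F$ effective and exceptional with simple normal crossing support. Put $D:=\pi^*(jL)-\lfloor F/m\rfloor$. Then $D\equiv A/m+\{F/m\}$, so $H^1(W,-D)=0$ by Kawamata--Viehweg vanishing. Also $\pi_*\cO_W(-D)=\cO_X(-jL)$. The Leray spectral sequence embeds $H^1(X,-jL)$ in $H^1(W,-D)$.
\end{proof}

\begin{prop}\label{p:index}
We have $1\le r\le4$. If $r=4$ then $d=1$, and if $r=3$ then $d=2$. If $r=2$ then $h^0(L)\geq d+2$. If $r=1$ then $d$ is even and $h^0(L)\geq d/2+3$.
\end{prop}

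\begin{proof}
Suppose that $r<0$. We first show that $K_X$ is nef. Let $C$ be an irreducible curve with $K_X\cdot C<0$. As $\dim X=3$, the deformation space of the normalization map of $C$, with varying source, has dimension at least $-K_X\cdot C>0$. This map is birational onto its image, so the images form an infinite family of curves. They all lie in the base locus of $|mK_X|$, which has dimension at most one for suitable $m$. This is absurd.

Now let $X_{\min}$ be a projective terminal minimal model of $X$. By the negativity lemma, $K_X$ and $K_{X_{\min}}$ have the same pullback to a common resolution. Both spaces have rational singularities, so $\chi(mK_X)=\chi(mK_{X_{\min}})$ for sufficiently divisible $m$. Comparing coefficients gives $K_X\cdot c_2(X)=K_{X_{\min}}\cdot c_2(X_{\min})$. The right side is nonnegative by Miyaoka's theorem \cite{Miy87}, and the left side is $-24$. Hence $r>0$.

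For $0<j<r$, Lemma \ref{l:van} and Serre duality show that $-jL$ has no cohomology. So $\chi(tL)$ vanishes at $t=-1,\dots,1-r$. It is a nonzero polynomial of degree at most three, whence $r\le4$. For $r=3,4$ the equation $\chi(-L)=0$ determines $d$. Finally, $h^2(L)=h^1(-(r+1)L)=0$, so $h^0(L)\geq\chi(L)$. The last two assertions follow from \eqref{e:rr}.
\end{proof}

If $L$ is free, we can pass to a projective Fano threefold.

\begin{prop}\label{p:free}
Suppose that $|L|$ has no base points. If $r=2$, then $d\le5$. If $r=1$, then $d\le18$ or $d=22$.
\end{prop}

\begin{proof}
Here $d>0$. Let $X\to\overline X$ be the Stein factorization of the morphism given by $|L|$. It is birational. It contracts no divisor, since a prime divisor $G\sim kL$ has $L^2\cdot G=kd>0$. So $X$ is a small resolution of $\overline X$. It follows that $\overline X$ is a Fano threefold with terminal Gorenstein singularities, with $\Pic\overline X=\bZ A$, $K_{\overline X}=-rA$ and $A^3=d$.

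Every Fano threefold with terminal Gorenstein singularities deforms to a smooth Fano threefold \cite{Nam97}, and such a smoothing identifies the Picard groups, compatibly with canonical classes \cite{JR11}. Thus there is a smooth Fano threefold with Picard number one, index $r$ and degree $d$. By Iskovskikh's classification \cite[\S12.2]{IP99}, $d$ is as stated.
\end{proof}

\section{Bounds on the degree}\label{s:bounds}

The purpose of this section is to remove the hypothesis from Proposition \ref{p:free}.

\begin{thm}\label{t:bound}
If $r=2$, then $d\le5$. If $r=1$, then $d\le18$ or $d=22$.
\end{thm}

Together with Proposition \ref{p:index} and \eqref{e:rr}, this proves that (1) implies (3) in Theorem \ref{t:main}, with $x=c_1(L)$ and $c_1(X)=rx$.

\subsection{The linear system $|L|$}
Put $n:=h^0(L)$ and assume that $n\geq2$. Let $\varphi:X\dashrightarrow\bP^{n-1}$ be the map defined by $|L|$. Since $L$ generates $\Pic X$, \emph{every member of $|L|$ is a prime divisor}. In particular, a given prime divisor lies in at most one member, and $|L|$ has no fixed component.

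\begin{lem}\label{l:indec}
There do not exist nonconstant rational functions $u,v$ and a nonzero section $s$ such that $s$, $us$, $vs$ and $uvs$ all belong to $H^0(X,L)$.
\end{lem}

\begin{proof}
We would have $\dv(s)+\dv(uvs)=\dv(us)+\dv(vs)$, with all four divisors prime. So $\dv(s)$ would equal $\dv(us)$ or $\dv(vs)$, making $u$ or $v$ constant.
\end{proof}

For a divisor $D$ on a model $W$, define $\deg D\in\bZ$ by $\pi_*D\sim(\deg D)L$. An effective divisor has nonnegative degree, and has degree zero only if it is exceptional. Since exceptional classes are independent,
\begin{equation}\label{e:deg}
h^0(W,D)\geq2\quad\Longrightarrow\quad\deg D\geq1 .
\end{equation}

\begin{lem}\label{l:psef}
An exceptional divisor $D$ on $W$ whose class is pseudoeffective is effective.
\end{lem}

\begin{proof}
Let $T$ be a closed positive current in the class of $D$. Then $\pi_*T$ is positive and exact. By the $\partial\bar\partial$-lemma it is $i\partial\bar\partial$ of a plurisubharmonic function on the compact manifold $X$, so it vanishes. Hence $T$ is supported on the exceptional locus and is a nonnegative combination of exceptional prime divisors. By independence of their classes, $T=D$.
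\end{proof}

\begin{lem}\label{l:surface}
If a subspace $U\subseteq H^0(X,L)$ has dimension at least six, then the map it defines has three-dimensional image.
\end{lem}

\begin{proof}
The image is not a curve, since a general member would then be reducible. Suppose that it is a surface, with resolution $Z$, and let $A$ be the pullback to $Z$ of the hyperplane class. Choose a model with a morphism $\psi:W\to Z$. Then $\deg\psi^*A=1$ and $h^1(\cO_Z)=0$.

Let $k:=\deg\psi^*K_Z$. The inclusion $\psi^*K_Z\to\Omega^2_W$ induces a nonzero map $\cO_X(kL)\to\Omega^2_X$. Since $L$ is effective and $h^{2,0}(X)=0$, this forces $k<0$. So $\deg\psi^*(K_Z+A)\le0$, and $K_Z+A$ is not big by \eqref{e:deg}. As $A$ is nef and big, $K_Z+\frac34A$ is not pseudoeffective.

The minimal model program for this divisor contracts $(-1)$-curves and ends with $\bP^2$ or a ruled surface over $\bP^1$. A general line or fibre gives a smooth rational curve $f\subset Z$ with $h^0(Z,f)\geq2$ and $\frac34A\cdot f<-K_Z\cdot f\le3$. Thus $A\cdot f\le3$, and $h^0(A-f)\geq h^0(A)-4\geq2$. By \eqref{e:deg}, both $\psi^*f$ and $\psi^*(A-f)$ have positive degree. This contradicts $\deg\psi^*A=1$.
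\end{proof}

Assume from now on that $n\geq6$. Choose a model on which
\[
\pi^*L\sim H+F,\qquad K_W=\pi^*K_X+R,
\]
where $|H|$ is the moving part of $|\pi^*L|$ and is free. The divisors $F$ and $R$ are effective and exceptional, and
\begin{equation}\label{e:adj}
K_W+rH\sim R-rF .
\end{equation}
By Lemma \ref{l:surface}, $H$ is big. Let $S\in|H|$ be general, and let $\Gamma$ be its intersection with a second general member. Both are smooth and irreducible. Write $g$ for the genus of $\Gamma$. Kawamata--Viehweg vanishing gives $h^1(\cO_S)=0$, and therefore $h^0(\Gamma,H)=n-2$.

\begin{lem}\label{l:genus}
We have $g\geq1$. If $h^0(K_W+H)=0$, then $h^0(K_W+2H)=g$.
\end{lem}

\begin{proof}
If $g=0$, then $H^3=n-3$. So the image of $\varphi$ is a threefold of minimal degree, of codimension at least two. It is then a rational normal scroll, possibly singular, or a cone over the Veronese surface \cite{EH87}. In either case its hyperplane class is a sum of two moving Weil divisors, contrary to Lemma \ref{l:indec}.

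If $h^0(K_W+H)=0$, then $h^0(K_S)=0$, because $h^1(K_W)=h^2(\cO_W)=0$. Also $h^1(K_W+H)=h^1(K_S)=0$. Restriction therefore gives isomorphisms
\[
H^0(W,K_W+2H)\cong H^0(S,K_S+H)\cong H^0(\Gamma,K_\Gamma).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:bound} in index two}
Suppose that $r=2$ and $d\geq6$, so that $n\geq8$. The divisor $K_W+H$ has degree $-1$ and hence no sections. By Lemma \ref{l:genus}, $K_W+2H$ has a nonzero section. So $R-2F\geq0$, by \eqref{e:adj} and Lemma \ref{l:psef}. This holds on every model resolving $|L|$.

If $|L|$ had a base curve, the divisor obtained by blowing up its generic point would have coefficient $1$ in $R$ and at least $1$ in $F$. Thus the base locus is finite. By Bertini's theorem, two general members of $|L|$ then meet in an integral curve $\Gamma_0$. Its dualizing sheaf is trivial, so it has arithmetic genus one, and $L|_{\Gamma_0}$ is globally generated because it has degree $d\geq2$.

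Now $H^1(\cO_X)=0$ and $H^2(-L)=H^1(-L)^*=0$. By the Koszul resolution of $\Gamma_0$, the map $H^0(X,L)\to H^0(\Gamma_0,L)$ is surjective. So $|L|$ is free, contradicting Proposition \ref{p:free}.\qed

\subsection{Anticanonical surfaces in index one}

\begin{prop}\label{p:elephant}
If $r=1$ and $n\geq13$, then $|L|=|{-K_X}|$ contains a normal surface with at worst du Val singularities.
\end{prop}

We need two results on projective threefolds $X'$ with $\bQ$-factorial terminal singularities.
\begin{itemize}
\item[(A)] Let $\cH'$ be a linear system without fixed components such that the pair $(X',\cH')$ is terminal. Then the base locus of $\cH'$ is a finite set of smooth points of $X'$, and a general member of $\cH'$ is smooth and lies in the smooth locus of $X'$ \cite[Lemma 1.22]{Ale94}.
\item[(B)] If $X'$ is Fano of Picard number one, then $(-K_{X'})^3\le64$. If $X'$ is not Gorenstein, the bound is $125/2$ \cite{Pro07}. The Gorenstein case follows from \cite{Nam97} and the smooth classification \cite{IP99}.
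\end{itemize}

\begin{proof}[Proof of Proposition \ref{p:elephant}]
Suppose first that $h^0(K_W+H)\neq0$. Since $h^0(K_W)=0$, we get $h^0(K_S)\neq0$. The surface $S_0:=\pi(S)\in|L|$ is integral with trivial dualizing sheaf. The subsheaf $\pi_*\omega_S\subseteq\omega_{S_0}\cong\cO_{S_0}$ has a nonzero global section, so it is all of $\omega_{S_0}$. Hence $S_0$ is normal with rational Gorenstein singularities, as required.

Assume then that $h^0(K_W+H)=0$. We will reach a contradiction.

\smallskip\noindent\emph{Step 1: $K_W+2H$ is big.}
Suppose that $g=1$, and put $D:=H|_S$. Then $K_S\cdot D<0$ and $h^1(\cO_S)=0$, so $S$ is rational. The divisor $K_S+D$ is effective and orthogonal to $D$. If it is nonzero, the Hodge index theorem shows that it has a component $e$ with $e^2<0$ and $(K_S+D)\cdot e<0$. This is a $(-1)$-curve orthogonal to $D$. Contracting such curves successively, we reach a surface on which $D\sim-K$. Hence $n-2=D^2\le9$, contrary to our hypothesis.

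So $g\geq2$ by Lemma \ref{l:genus}. Passing to a higher model does not change $H^0(K_W+2H)$, so we may assume that the moving part of $|K_W+2H|$ is free. Let $P$ be a general member of it. As $\deg(K_W+2H)=1$, \eqref{e:deg} gives $\deg P=1$ and $h^0(H-P)\le1$. In particular $|P|$ pushes forward to a subsystem of $|L|$, and $P$ is irreducible. Since $H|_P$ is free and big, $P\cap S$ is a smooth irreducible curve. Therefore
\[
n\ \le\ 1+h^0(P,H)\ \le\ 2+h^0(P\cap S,H)\ \le\ 3+H^2\cdot P\ \le\ 3+H^2\cdot(K_W+2H)\ =\ 2g+1 .
\]
Thus $h^0(P)=g\geq6$. By Lemma \ref{l:surface}, $P$ is big.

\smallskip\noindent\emph{Step 2: reduction to a Fano threefold.}
By \eqref{e:adj} and Lemma \ref{l:psef}, $K_W+H$ is not pseudoeffective. Run the minimal model program for the terminal pair $(W,|H|)$. It ends with a terminal pair $(X',\cH')$ and a Mori fibre space $X'\to Z$ on which $-(K_{X'}+H')$ is relatively ample, where $H'$ is the class of $\cH'$. By (A), $H'$ is Cartier and nef. By Step 1, $K_{X'}+2H'$ is big.

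If $\dim Z=2$, a general fibre $f$ has $H'\cdot f<-K_{X'}\cdot f=2$. Then $(K_{X'}+2H')\cdot f\le0$, contradicting bigness.

If $\dim Z=1$, a general fibre $\Phi$ is a smooth del Pezzo surface on which $D:=H'|_\Phi$ and $-K_\Phi-D$ are nef. So $h^0(\Phi,D)=\frac12D\cdot(D-K_\Phi)+1\le K_\Phi^2+1\le10$. As $n\geq13$, more than one member of $\cH'$ contains $\Phi$. But $\Phi$ corresponds to a prime divisor on $X$, which lies in at most one member of $|L|$.

Hence $Z$ is a point. Then $X'$ is Fano of Picard number one, and $H'^3<64$ by (B). A general member $S'\in\cH'$ is a smooth del Pezzo surface.

\smallskip\noindent\emph{Step 3: the system $\cH'$ is complete.}
We claim that no prime divisor $G\subset X$ has as its centre on $X'$ a base point $y$ of $\cH'$. Suppose otherwise. The graph of $\varphi$ in $X'\times\bP^{n-1}$ is the blow-up of the base ideal, so its fibre over $y$ has pure dimension two. Some component $T\subset\bP^{n-1}$ of this fibre contains $\varphi(G)$. At most one hyperplane contains $\varphi(G)$. So the linear span of $T$ has dimension at least $n-2\geq11$.

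Let $\Pi\subset\bP^{n-1}$ be the general hyperplane corresponding to $S'$. It cuts out, on the graph of $\varphi$, the graph of $\varphi|_{S'}$. Resolve $\cH'|_{S'}$ by blowing up its base points, including infinitely near ones, and let $m_i$ be their multiplicities. Then $\sum m_i^2\le H'^3<64$, so $m_i\le7$. The resolved system has degree at most $m_i$ on the $i$-th exceptional curve. The irreducible curve $T\cap\Pi$ is the image of one of these curves. Thus $T$ is a surface of degree at most $7$, and its span has dimension at most $8$. This contradiction proves the claim.

Dividing by a fixed section, identify $H^0(X,L)\subseteq H^0(X',H')$ with spaces of rational functions $\Lambda\subseteq\Lambda'$. Write $\ord_G\Lambda$ for the least order along $G$ of an element of $\Lambda$. Since $|L|$ is complete and has no fixed component,
\[
\Lambda=\{u\in\bC(X):\ \ord_Gu\geq\ord_G\Lambda\text{ for every prime divisor }G\subset X\}.
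\]
By the claim, $\Lambda$ generates the line bundle $H'$ at the generic point of the centre of every such $G$. So $\ord_G\Lambda'=\ord_G\Lambda$ for all $G$, and $\Lambda'=\Lambda$.

\smallskip\noindent\emph{Step 4: a decomposition of $H'$.}
Write $H'=A+B$, with Weil divisors $A:=-(K_{X'}+H')$ and $B:=K_{X'}+2H'$. We have $h^0(B)\geq g\geq2$. Since $-B-K_{X'}=2A$ is ample, $H^1(X',-B)=0$. The sequence
\[
0\to\cO_{X'}(-B)\to\cO_{X'}(A)\to\cO_{S'}(-K_{S'})\to0
\]
then gives $h^0(A)\geq h^0(-K_{S'})\geq2$. Take independent sections $a_0,a_1$ of $A$ and $b_0,b_1$ of $B$. By Step 3, the four products $a_ib_j$ belong to $H^0(X,L)$. This contradicts Lemma \ref{l:indec}.
\end{proof}

\subsection{Proof of Theorem \ref{t:bound} in index one: deforming the pair}
Suppose that $r=1$ and $d\geq20$. Then $n\geq13$, so there is a surface $\Sigma\in|L|$ with at worst du Val singularities. Its minimal resolution $\widetilde\Sigma$ is a K3 surface. We will deform $X$ until $L$ becomes free.

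For such a surface, $\Ext^1(\Omega_\Sigma,\cO_\Sigma)$ has dimension $20$, and $\Ext^2(\Omega_\Sigma,\cO_\Sigma)=H^0(\Omega_\Sigma)^*=0$. There is a finite surjection $\Def(\widetilde\Sigma)\to\Def(\Sigma)$ of Kuranishi spaces, under which each deformation of $\widetilde\Sigma$ is the minimal resolution of the corresponding deformation of $\Sigma$ \cite{BW74}.

The Kuranishi space $\Def(X,\Sigma)$ of the pair has tangent space $T^1$ and obstruction space $T^2$, where $T^i$ is the hypercohomology of the complex $[T_X\to\cO_\Sigma(\Sigma)]$ in degrees $0$ and $1$; see \cite{Ran89}. This complex surjects onto $[T_X|_\Sigma\to\cO_\Sigma(\Sigma)]$, which computes $\Ext^i(\Omega_\Sigma,\cO_\Sigma)$. The kernel is $T_X(-\Sigma)\cong\Omega_X^2$. Since $h^{2,1}(X)=0$ and $h^{2,2}(X)=1$, we obtain an exact sequence
\[
0\to T^1\to\Ext^1(\Omega_\Sigma,\cO_\Sigma)\to\bC\to T^2\to0 .
\]
So $\Def(X,\Sigma)$ embeds in $\Def(\Sigma)$, and its dimension is at least $\dim T^1-\dim T^2=19$. Its preimage in $\Def(\widetilde\Sigma)$ has the same dimension. By local Torelli, the K3 surfaces of Picard number at least two lie in countably many $18$-dimensional subspaces of $\Def(\widetilde\Sigma)$. Hence there is an arbitrarily small deformation $(X_t,\Sigma_t)$ such that the minimal resolution of $\Sigma_t$ has Picard number at most one.

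Put $L_t:=\cO_{X_t}(\Sigma_t)$. Its restriction to $\Sigma_t$ has square $d>0$. The resolution therefore has no $(-2)$-curve, and $\Sigma_t$ is a smooth K3 surface of Picard number one. By semicontinuity, $h^1(\cO_{X_t})=h^2(L_t)=0$, so $h^0(L_t)\geq\chi(L_t)\geq13$. Thus $L_t|_{\Sigma_t}$ is effective, and hence ample. An ample line bundle on a K3 surface of Picard number one is globally generated \cite{SD74}. Its sections lift to $X_t$, so $L_t$ is globally generated.

As $L_t^3=d>0$, the manifold $X_t$ is Moishezon. It is a homology $\CP^3$ of index one and degree $d$. Proposition \ref{p:free} gives $d=22$.\qed

\section{Examples}\label{s:examples}

The rational projective threefolds $\bP^3$, $Q^3$ and $V_{22}$ account for the first two rows of the table and for $d=22$ \cite{IP99}. In this section we construct a rational Moishezon homology $\CP^3$ for each remaining pair $(r,d)$. By \eqref{e:rr} and the Wall--Jupp classification, this completes the proof of Theorem \ref{t:main}.

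\subsection{Blowing up an immersed curve}
By an \emph{immersed rational curve} in a surface we mean the image of an unramified morphism $\nu$ from $\bP^1$. Such a morphism is \'etale over the normalization of its image, so by Riemann--Hurwitz it is that normalization. All local branches of the image are smooth.

Let $V$ be $\bP^3$ or $Q^3$, and write $H$ for its hyperplane class and the pullbacks of this class. Let $S\in|aH|$ be a smooth surface, and let $C\subset S$ be an immersed rational curve.

\begin{lem}\label{l:blowup}
There is a compact complex manifold $Y$ with a modification $\beta:Y\to V$ such that:
\begin{itemize}
\item[(1)] the strict transform $\widetilde S$ is isomorphic to $S$, with normal bundle $N:=aH-C$;
\item[(2)] $K_Y=\beta^*K_V+aH-\widetilde S$;
\item[(3)] $H^*(Y,\bZ)$ is torsion free with Betti numbers $1,0,2,0,2,0,1$, and $H,\widetilde S$ is a basis of $H^2(Y,\bZ)$.
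\end{itemize}
\end{lem}

\begin{proof}
Away from the singular points of $C$, blow up $C$. In a small ball around a singular point, order the branches $C_1,\dots,C_k$. Blow up $C_1$, then the strict transform of $C_2$, and so on. At each stage the centre is a divisor in the strict transform of $S$. So this transform remains isomorphic to $S$, and each centre maps isomorphically to its branch. Over the punctured ball the result is the blow-up of $C$, and the pieces glue to a manifold $Y$.

Let $E$ be the reduced exceptional divisor. Over each ball, $E$ is the sum of the divisors $E_i$ lying over the branches, and no centre is contained in an earlier $E_i$. Hence $K_Y=\beta^*K_V+E$, $\beta^*S=\widetilde S+E$, and $E|_{\widetilde S}=C$. This gives (1) and (2).

Over each ball, iterating the blow-up formula gives $R\beta_*\bZ\cong\bZ\oplus\bigoplus_i\bZ_{C_i}[-2]$, with $\bZ_{C_i}$ generated by the class of $E_i$. Globally, then, the only nonzero higher direct image is $R^2\beta_*\bZ\cong\nu_*\bZ_{\bP^1}$, and $E$ generates its global sections. The second page of the Leray spectral sequence consists of $H^*(V,\bZ)$ and $H^*(\bP^1,\bZ)$, in even total degrees. This proves (3).
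\end{proof}

The following lemma supplies the curves we need.

\begin{lem}\label{l:curves}
Let $S$ be a smooth del Pezzo surface and $C_1\subset S$ an immersed rational curve. Let $|C_2|$ be a free linear system whose general member is a smooth rational curve. If $C_1\cdot C_2>0$, then $|C_1+C_2|$ contains an immersed rational curve.
\end{lem}

\begin{proof}
A general $C_2$ meets $C_1$ transversally at a smooth point. Glue their normalizations there, to obtain an unramified map from a nodal curve of genus zero. Let $\mathcal{N}$ be its normal line bundle. The subsheaf of sections vanishing at the node is the direct sum of the normal bundles of the two components. These have degrees $-K_S\cdot C_i-2\geq-1$, so the subsheaf has no $H^1$. Thus $H^1(\mathcal{N})=0$, and some section of $\mathcal{N}$ is nonzero at the node. The map therefore has a deformation which smooths the node. The nearby maps are unramified and have source $\bP^1$.
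\end{proof}

\subsection{Contracting the surface}

\begin{prop}\label{p:construct}
Let $S\to\bP^1$ be a fibration whose general fibre $f$ is a line or a conic, and whose singular fibres are pairs of distinct lines. Put $e:=H\cdot f\in\{1,2\}$, and let $k$ be the number of singular fibres. Suppose that $N\cdot f=-1$, and that every singular fibre has a component on which $N$ has degree $-1$. Then $V$ is bimeromorphic to a Moishezon homology $\CP^3$ of index $2/e$ and degree
\begin{equation}\label{e:degree}
d=H^3+3e\,H^2\cdot S+3e^2\,H\cdot N+e^3N^2+k .
\end{equation}
\end{prop}

\begin{proof}
Let $f_1,\dots,f_k\subset\widetilde S$ be the given components. They are disjoint. The normal bundle of each in $Y$ is an extension of $\cO(-1)$ by $\cO(-1)$, so it is $\cO(-1)^{\oplus2}$. Let $Y\dashrightarrow Y^+$ be the Atiyah flop of these curves. On $\widetilde S$ it contracts the $f_i$. The transform $S^+$ is thus a $\bP^1$-bundle over $\bP^1$ whose normal bundle has degree $-1$ on the fibres. By the Fujiki--Nakano criterion \cite{FN72}, $Y^+$ is the blow-up $\sigma:Y^+\to X$ of a compact complex manifold along a smooth rational curve, with exceptional divisor $S^+$.

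As $X$ is bimeromorphic to $V$, it is Moishezon and simply connected. It is obtained from $Y$ by $k$ blow-ups and $k+1$ blow-downs of smooth rational curves. So by Lemma \ref{l:blowup}(3) and the blow-up formula, it has the integral homology of $\CP^3$.

Identify $H^2(Y^+,\bZ)$ with $H^2(Y,\bZ)$ by strict transform. Then $\sigma^*H^2(X,\bZ)$ is the subgroup of classes of degree zero on $f$. It is generated by $L:=H+e\widetilde S$, which is big. Adjunction on $S$ gives $(K_V+aH)\cdot f=-2$, so $K_V+aH=-\frac2eH$. By Lemma \ref{l:blowup}(2),
\[
\sigma^*K_X=K_{Y^+}-S^+=-\tfrac2eH-2\widetilde S=-\tfrac2eL .
\]
The first four terms of \eqref{e:degree} are the expansion of $(H+e\widetilde S)^3$ on $Y$. If $k>0$, then $e=2$ and $L\cdot f_i=-1$, so each flop changes $L^3$ by $-(L\cdot f_i)^3=1$.
\end{proof}

\subsection{Index two}\label{ss:ex2}
Let $V=Q^3$ and $a=1$, so that $S=\bP^1\times\bP^1$. Let $f,f'$ be the two rulings. For $m\geq1$, the class $C=2f'+mf$ contains an immersed rational curve by Lemma \ref{l:curves}. Here $N=-f'+(1-m)f$, so
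\[
N\cdot f=-1,\qquad H\cdot N=-m,\qquad N^2=2m-2 .
\]
Proposition \ref{p:construct} applies with $e=1$ and $k=0$. It gives a threefold of index two and degree
\[
d=2+6-3m+(2m-2)=6-m .
\]
This realizes every $d\le5$, and justifies Example \ref{ex:intro}.

For $m=5$ and $m=7$ we have $d=\pm1$, so Poincar\'e duality gives $H^*(X,\bZ)=\bZ[x]/(x^4)$. The map $X\to\CP^\infty$ classifying $x$ is homotopic to a map into $\CP^3$. This map is an isomorphism on cohomology, and hence a homotopy equivalence.

\subsection{Index one}\label{ss:ex1}
Take either $V=Q^3$ and $a=2$, or $V=\bP^3$ and $a=3$. Then $S$ is a del Pezzo surface of degree $6-a$, and $H|_S=-K_S$. Put $k:=a+2$, and write $S$ as the blow-up of $\bP^2$ in $k+1$ points, with line class $\ell$ and exceptional curves $e_0,\dots,e_k$. The class $f:=\ell-e_0$ defines a conic bundle with $k$ singular fibres $e_i+(f-e_i)$, $1\le i\le k$.

For $j\geq0$ and $\epsilon\in\{0,1\}$, set
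\[
N:=-\ell-jf+e_1+\dots+e_{k-\epsilon}.
\]
Then $N\cdot f=-1$, and $N\cdot e_i=-1$ for $1\le i\le k-\epsilon$. If $\epsilon=1$, then $N\cdot(f-e_k)=-1$. So the numerical hypotheses of Proposition \ref{p:construct} hold.

The class $C=aH-N$ decomposes as
\[
C=C_0+\sum_{i=1}^{a}(H-e_i)+jf,\qquad
C_0:=\begin{cases}\ell-e_{a+1}-e_{a+2},&\epsilon=0,\\ \ell-e_{a+1},&\epsilon=1.\end{cases}
\]
Here $C_0$ is the class of a line or of a conic. The systems $|H-e_i|$ and $|f|$ are free, and their general members are smooth conics or twisted cubics. We have $C_0\cdot(H-e_i)>0$ for $1\le i\le a$, and $(C-jf)\cdot f=2a+1>0$. Adding the summands to $C_0$ one at a time, Lemma \ref{l:curves} shows that $|C|$ contains an immersed rational curve.

Put $u:=2j-k+\epsilon$. Then $H\cdot N=-3-u$ and $N^2=1+u$. Proposition \ref{p:construct}, with $e=2$, gives a threefold of index one and degree
\[
d=H^3+6(6-a)-12(3+u)+8(1+u)+k=
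\begin{cases}18-8j-4\epsilon,&V=Q^3,\\ 16-8j-4\epsilon,&V=\bP^3.\end{cases}
\]
Every even integer $d\le18$ occurs. This completes the proof of Theorem \ref{t:main}.\qed

\end{document}
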